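\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\newtheorem{example}[teo]{Example}
\theoremstyle{remark}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pal}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Rad}{Rad}

\begin{document}

\title[Semicomplete vector fields in dimension three]{The dynamics of semicomplete vector fields\\ with an isolated zero in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a germ of semicomplete holomorphic vector field with an isolated zero at the origin $O$ of $\C^n$. Ghys asked whether the second jet of $X$ at $O$ must be different from zero. Rebelo proved this for $n=2$ by means of the separatrix theorem of Camacho and Sad, which is false in higher dimension. We prove that for $n=3$ semicompleteness forces the existence of a separatrix, and we deduce that Ghys' question has an affirmative answer in dimension three.
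\end{abstract}

\maketitle

\section{Introduction}

A basic problem about holomorphic flows is to understand how degenerate the zeros of a complete vector field can be. It concerns, in particular, all holomorphic vector fields on compact complex manifolds. On surfaces the isolated zeros are well understood (\cite{R}, \cite{GR}). In higher dimension much less is known (see the surveys \cite{RR3}, \cite{Re}).

The local trace of completeness is the following notion, due to Rebelo \cite{R}. A holomorphic vector field $X$ on a manifold $U$ is {\em semicomplete} if for every $z\in U$ there is a solution $\phi\colon\Omega\to U$ of $\phi'=X(\phi)$, $\phi(0)=z$, defined on a domain $\Omega\subset\C$, such that $\phi(t)$ leaves every compact subset of $U$ when $t$ tends to a point of $\partial\Omega\subset\C$. The restriction of a complete vector field to any open set is semicomplete.

\begin{example}
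The vector field $z^k\partial_z$ is not semicomplete near $0\in\C$ if $k\ge3$, because its solutions behave like $t^{-1/(k-1)}$ and are multivalued. On the other hand, $\sum z_j^2\partial_{z_j}$ extends to $(\Pal^1)^n$. So a complete vector field may have an isolated zero with vanishing linear part.
\end{example}

Ghys asked whether the second jet of a semicomplete vector field at an isolated zero is always different from zero. The affirmative statement is known as {\em Ghys' conjecture} (\cite{RR1}, \cite{RR3}, \cite{Re}).

\begin{teo}[Rebelo, \cite{R}]
Ghys' conjecture holds in dimension two.
\end{teo}

A {\em formal separatrix} of $X$ at $O$ is a nonzero $\hat\gamma\in(\xi\C[[\xi]])^n$ such that $X(\hat\gamma)\wedge\hat\gamma'=0$; it is a {\em separatrix} if it converges. Rebelo restricts $X$ to a separatrix, which exists by the theorem of Camacho and Sad \cite{CS}. In dimension three this argument breaks down, since G\'omez-Mont and Luengo \cite{GL} found isolated zeros without separatrices. Their examples are not semicomplete, which leads to a second question (see \cite{RR3}): does a semicomplete vector field always have a separatrix? A partial result was obtained in the presence of another vector field.

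\begin{teo}[Rebelo and Reis, \cite{RR1}]
Let $V$ be a compact complex $3$-manifold whose automorphism group has dimension at least two. Then the second jet of a holomorphic vector field on $V$ does not vanish at an isolated zero.
\end{teo}

We answer both questions for isolated zeros in dimension three, with no further hypothesis.

\begin{teo}\label{main}
Let $X$ be a semicomplete holomorphic vector field on a neighbourhood of $O\in\C^3$, with an isolated zero at $O$. Then $X$ has a separatrix at $O$. If the linear part $DX_O$ is nilpotent (possibly zero), then $u'=X(u)$ has a nonconstant solution which is holomorphic on some set $\{|t|>R\}$ and tends to $O$ as $t\to\infty$.
\end{teo}

\begin{cor}\label{ghys}
Ghys' conjecture holds in dimension three. More precisely, let $X$ be as in Theorem \ref{main}, with $DX_O=0$, and let $X_2$ be its quadratic part. Then $X_2(v)=-v$ for some $v\ne0$, and $X$ has a smooth separatrix tangent to $v$.
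\end{cor}

\begin{cor}\label{stein}
Let $X$ be a complete holomorphic vector field on a complex $3$-manifold $V$. Every isolated zero of $X$ with nilpotent linear part lies on an invariant rational curve. In particular, if $V$ is Stein then $X$ has a nonzero eigenvalue at every isolated zero.
\end{cor}

Our approach comes from Molino's work \cite{Mo} on maps tangent to the identity. There a non-vanishing index leads to a chain of blow-ups. In the worst case the chain ends at a corner of saddle-node type, where no formal invariant curve leaves the exceptional divisor. Molino's idea is that such a corner is still useful: over sectors it carries invariant curves of the shape $x_2\sim c/\log x_1$. We exploit the fact that curves of this kind are multivalued, and so cannot occur for a semicomplete vector field.

To find the right corner we use the Poincar\'e--Hopf index in place of the residual index. This step is close in spirit to the formulas of A'Campo \cite{A} and of Camacho, Lins Neto and Sad \cite{CLS}, and it needs no information on the global dynamics in the exceptional divisor. It leads either to a formal separatrix or to a corner with multivalued solutions. Formal separatrices are then realized on large sectors by a contraction argument, as in \cite{Ha} and \cite{Mo}. Sectorial solutions were already used to test semicompleteness in \cite{RR2}. The conjecture in dimension $n\ge4$ is not settled here (see Remark \ref{higher}).

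\section{Blow-up}

From now on, until the proof of Theorem \ref{main}, $X$ is a holomorphic vector field on a small ball $B\subset\C^3$ centered at $O$. We assume that it vanishes only at $O$ and that $DX_O$ is nilpotent.

A {\em model} is a proper holomorphic map $\pi\colon M\to B$ from a complex orbifold, which factors through the blow-up of $O$, is an isomorphism over $B\setminus\{O\}$, and is such that the compact divisor $D=\pi^{-1}(O)$ has normal crossings. Blowing up a point of $D$ gives another model.

All local computations at $p\in D$ take place in an {\em adapted chart}. This is an orbifold chart centered at $p$, with coordinates $(x_1,\dots,x_r,y_1,\dots,y_{3-r})$, in which $D=\{x_1\cdots x_r=0\}$. It comes with a finite group $G$ fixing $p$. Outside $D$ the map $\pi$ is a local biholomorphism whose fibers are the orbits of $G$. By averaging, we choose the $x_j$ so that every element of $G$ preserving each branch of $D$ multiplies each $x_j$ by a $|G|$-th root of unity. Since $\pi$ factors through the blow-up of $O$, in multi-index notation we have
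\begin{equation}\label{pi}
\pi=x^m\varphi,\qquad m_1,\dots,m_r\ge1,
\end{equation}
where $\varphi$ is holomorphic with values in $\C^3\setminus\{O\}$. We still write $X$ for the pull-back of $X$. By \eqref{pi}, a formal curve through a point of $D$, tangent to $X$ and not contained in $D$, projects to a formal separatrix.

A holomorphic (or formal) vector field is {\em logarithmic} if it is tangent to $D$, that is, if it has the form
\[
Y=\sum_j A_j\,x_j\partial_{x_j}+\sum_l B_l\,\partial_{y_l}.
\]
We call $A_j$ and $B_l$ its {\em coefficients}. Logarithmic vector fields are the sections of a vector bundle $\cT$. We write $Y[p]\in\cT_p$ for the value of $Y$ as a section of $\cT$. Thus $Y[p]=0$ means that all coefficients vanish at $p$, whereas $p$ is a zero of $Y$ in the ordinary sense as soon as the $B_l$ do.

\begin{defn}
A point $p\in D$ is {\em elementary} if in an adapted chart $X=x^aY$, where $a\in\Z^r$, the vector field $Y$ is logarithmic, and either $p$ is not a zero of $Y$ or $DY_p$ is not nilpotent.
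\end{defn}

We need the following reduction theorem, which rests on Panazzolo's algorithm \cite{P}; see also \cite[Theorem A]{RR2}.

\begin{teo}[McQuillan and Panazzolo, \cite{MP}]\label{MP}
Consider a singular holomorphic foliation by curves near a compact subset of a complex $3$-manifold. After finitely many weighted blow-ups with centers in the successive singular sets, one obtains an orbifold in whose charts the foliation is generated by vector fields with non-nilpotent linear part at each of their zeros.
\end{teo}

\begin{lemma}\label{model}
Either $X$ has a separatrix, or there is a model in which all points of $D$ are elementary. Moreover, if an elementary point $p$ is a zero of $Y$, then all points above $p$ in the blow-up of $p$ are elementary.
\end{lemma}

\begin{proof}
A vector field $Y$ tangent to a smooth center $\Gamma$ lifts holomorphically to the blow-up of $\Gamma$, and the lift is tangent to the exceptional divisor. A zero of the lift on this divisor is an eigendirection in the normal space to $\Gamma$ at a zero of $Y$. Let $\alpha_1$ be its eigenvalue, and let $\alpha_j$, $j>1$, be the other normal eigenvalues. Then the eigenvalues of the lift are
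\begin{equation}\label{eig}
\alpha_1,\qquad \alpha_j-\alpha_1\quad(j>1),\qquad\text{and those of }Y|_\Gamma.
\end{equation}
So no nilpotent zero is created. This proves the second assertion.

Now apply Theorem \ref{MP} to the foliation of $X$ on the blow-up of $O$. If a component of the divisor over $O$ is not invariant, a leaf transverse to it at a general point projects to a separatrix. Otherwise apply the canonical embedded resolution \cite{BM} to this divisor. It commutes with local isomorphisms. Hence it makes sense on orbifolds, and its centers are invariant under the flows of the local generators $Y$ of the foliation. These generators therefore lift to logarithmic vector fields without nilpotent zeros. Finally, the meromorphic function $X/Y$ has neither zeros nor poles outside $D$, so it is $x^a$ times a unit. We absorb the unit into $Y$.
\end{proof}

\begin{remark}
If $X$ is semicomplete and $DX_O=0$, ordinary blow-ups suffice, by \cite[Corollary C]{RR2}. For Corollary \ref{ghys} one may thus assume that $M$ is a manifold and that all the groups $G$ are trivial.
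\end{remark}

\section{Poincar\'e--Hopf index}

Let $\mu$ be the Poincar\'e--Hopf index of $X$ at $O$, that is, the degree of $X/|X|$ on a small sphere. Since $X$ is holomorphic and $DX_O$ is not invertible, we have $\mu\ge2$ (see \cite[Appendix B]{Mi}). We shall localize the non-vanishing of $\mu-1$ on the divisor of a model.

For $p\in D$, the vectors $(x_j\partial_{x_j})[p]$, $1\le j\le r$, depend only on the branches of $D$ at $p$ and not on the adapted chart. Set
\[
\cC_p=\Big\{\sum_j\lambda_j\,(x_j\partial_{x_j})[p]\ :\ \lambda_j\ge0,\ \lambda\ne0\Big\}\subset\cT_p .
\]
This cone is convex. If $f$ is holomorphic near $p$, then $df$ is a section of $\cT^*$, and
\begin{equation}\label{kill}
df(v)=0\qquad\text{for all }v\in\cC_p .
\end{equation}
In an adapted chart the union of the cones is given by $A\ne0$, $A_j\ge0$, $A_jx_j=0$ and $B_l=0$. So it is closed in the complement of the zero section of $\cT$.

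\begin{defn}
A point $p\in D$ is {\em radial} if there are points $q_k\notin D$ tending to $p$, and numbers $c_k\in\C^*$, such that $c_kX(q_k)$ converges in $\cT$ to a vector of $\cC_p$. The set of radial points is denoted by $\Rad(M)$.
\end{defn}

\begin{prop}\label{radial}
For every model, $\Rad(M)$ is compact and nonempty. The blow-up $M'\to M$ of a point of $D$ sends $\Rad(M')$ into $\Rad(M)$.
\end{prop}

\begin{proof}
Fix a metric on $\cT$. The unit vectors over $D$ which are limits of multiples of $X$ form a compact set. Its intersection with the union of the cones is compact and projects onto $\Rad(M)$.

Let $p'\in D'$ lie above $p$. Near $p'$ each $x_j$ is a monomial times a unit, and $x_1\cdots x_r$ vanishes on every branch of $D'$. So the differential of the blow-up extends to a map $\cT'\to\cT$, and by \eqref{kill} this map sends $\cC_{p'}$ into $\cC_p$. This gives the last assertion.

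It remains to find a radial point. Cover $D$ by finitely many adapted charts in which $|x_j|<1/2$. In each of them consider, outside $D$, the continuous vector field
\[
\sum_{j=1}^r\frac{\log|x_j|}{\log|x_1\cdots x_r|}\;x_j\partial_{x_j}.
\]
Its coefficients are positive with sum $1$, and the $j$-th one tends to $0$ at the points of $D$ where $x_j\ne0$. Hence it is bounded in $\cT$, and all its limit values at any $p\in D$ belong to $\cC_p$. By convexity these two properties survive if we average over $G$ and glue by a partition of unity. We obtain a continuous vector field $E$ on a punctured neighbourhood of $O$ with the same properties.

If $q_k\to p$ and $E(q_k)\to\sum\lambda_j(x_j\partial_{x_j})[p]$, then \eqref{pi} and \eqref{kill} give, at $z_k=\pi(q_k)$,
\[
E(z_k)=\langle m,\lambda\rangle z_k+o(|z_k|),\qquad\langle m,\lambda\rangle>0.
\]
By compactness of $D$, it follows that $E$ points outwards on all small spheres. So it has degree $1$ there. As $\mu\ne1$, the linear homotopy from $E$ to $X$ must vanish somewhere on each small sphere, and at such a point $X$ is proportional to $E$. Any accumulation point in $D$ of these points is radial.
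\end{proof}

\begin{cor}\label{chain}
For every model $M_0$ there is an infinite sequence of points $p_k\in\Rad(M_k)$, where $M_{k+1}$ is the blow-up of $M_k$ at $p_k$ and $p_{k+1}$ lies above $p_k$.
\end{cor}

\begin{proof}
Blow-ups of distinct points commute, so the models $M$ obtained from $M_0$ by finitely many blow-ups of points form a directed system. The inverse limit of the nonempty compact sets $\Rad(M)$ is nonempty. Any of its elements determines such a sequence.
\end{proof}

\section{Dynamics}

We now add the assumption that $X$ is semicomplete. Multiplying $X$ by a nonzero constant affects none of our assumptions. Semicompleteness will be used only through the following criterion of \cite{R}.

\begin{lemma}\label{univ}
Let $z\colon[0,1]\to B$ and $t\colon[0,1]\to\C$ be piecewise smooth, with $z'=t'X(z)$. If $t(1)=t(0)$, then $z(1)=z(0)$.
\end{lemma}

\begin{proof}
Assume $t(0)=0$, and let $\phi$, defined on $\Omega$, be the solution through $z(0)$ given by semicompleteness. As long as $t$ stays in $\Omega$ we have $z=\phi\circ t$. Since $z$ has compact image, $t$ cannot reach $\partial\Omega$.
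\end{proof}

The next two lemmas express the nilpotency of $DX_O$.

\begin{lemma}\label{val}
Let $K$ be a field with a discrete valuation $\nu$ and a derivation $\partial$ such that $\nu(\partial f)>\nu(f)$ for all $f\ne0$. Let $J$ be a $3\times3$ matrix over the valuation ring which is nilpotent modulo the maximal ideal. If $\partial\eta+\chi\eta=J\eta$, with $\chi\in K$ and $0\ne\eta\in K^3$, then $\nu(\chi)>0$.
\end{lemma}

\begin{proof}
Comparing orders gives $\nu(\chi)\ge0$. If $\nu(\chi)=0$, the leading coefficient of $\eta$ would be an eigenvector of the reduction of $J$ with nonzero eigenvalue.
\end{proof}

\begin{lemma}\label{pos}
Let $\hat S$ be a smooth formal invariant submanifold through $p\in D$, possibly of dimension three, on which $x_1,\dots,x_r$ are part of a coordinate system. Assume that $X|_{\hat S}=x^cZ$, where $c\in\Z^r$, $Z$ is logarithmic and $Z[p]\in\cC_p$. Then $c_j>0$ for all $j$.
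\end{lemma}

\begin{proof}
If all entries of $k\in\Z^r$ are positive, $Z$ sends $x^k$ times a unit to $x^k$ times a unit. By \eqref{pi}, the maximal ideal $\mathfrak m$ of $O$ generates the ideal $(x^m)$ on $\hat S$, and some linear function $f$ on $\C^3$ becomes $x^m$ times a unit. Then $Xf$ is $x^{m+c}$ times a unit, and $Xf\in\mathfrak m$ gives $c_j\ge0$. It follows that $X^3f$ is $x^{m+3c}$ times a unit. But $X^3f\in\mathfrak m^2$ by nilpotency, so $3c_j\ge m_j$.
\end{proof}

We first show that it is enough to find a formal separatrix. The construction of a sectorial solution follows classical lines (see \cite{W}). What matters is that in the time variable the sector has opening greater than $2\pi$.

\begin{prop}\label{formal}
If $X$ has a formal separatrix, then $u'=X(u)$ has a nonconstant solution which is holomorphic for large $|t|$ and tends to $O$ as $t\to\infty$.
\end{prop}

\begin{proof}
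Write $X(\hat\gamma)=h\hat\gamma'$ with $h\in\C((\xi))$. Here $h\ne0$, because the zero of $X$ is isolated. Clearly $\ord h\ge1$, and equality would give a nonzero eigenvalue of $DX_O$. So $\ord h=\kappa+1$ with $\kappa\ge1$. After a formal change of parameter we may assume that
\begin{equation}\label{time}
\frac{d\xi}{h}=dt,\qquad t=\omega\xi^{-\kappa}+\omega'\log\xi,\qquad\omega\ne0.
\end{equation}
Now $h$ converges, and $\hat\gamma$ is a formal solution of the analytic system
\begin{equation}\label{ode}
h(\xi)\,z'=X(z).
\end{equation}
Rotations and ramifications of $\xi$ preserve the form \eqref{time}, with new constants $\omega$, $\omega'$, $\kappa$.

\smallskip
{\em The linearized system.} Consider $h\eta'=DX(\hat\gamma)\eta$. By the Hukuhara--Turrittin theorem (\cite[Chapter 3]{PS}), after a ramification there is $\hat P\in GL_3(\C((\xi)))$ such that $\eta=\hat Pv$ transforms this system into
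\[
\xi v'=(\Lambda+C)v .
\]
Here $\Lambda$ is diagonal with entries $\Lambda_j\in\xi^{-1}\C[\xi^{-1}]$, and $C$ is constant and commutes with $\Lambda$. If $\Lambda_j\ne0$, let $e_j\xi^{-d_j}$ be its most singular term.

The linearized system has the nonzero solution $X(\hat\gamma)$. If no $\Lambda_j$ were zero, the equation $\Lambda v=\xi v'-Cv$ would have no nonzero solution in $\C((\xi))^3$, as one sees by comparing orders. Hence {\em at most two $\Lambda_j$ are nonzero}.

Next, {\em $d_j<\kappa$ whenever $\Lambda_j\ne0$}. Indeed, choose a constant $v\ne0$ with $\Lambda v=\Lambda_jv$ and $Cv=\alpha v$. Then $\eta=\hat Pv$ satisfies
\[
h\eta'+\frac h\xi(\Lambda_j+\alpha)\eta=DX(\hat\gamma)\eta,
\]
and Lemma \ref{val} applies with $\partial=h\,d/d\xi$.

The set of $\xi$ in the unit circle where $\re(e_j\xi^{-d_j})\le0$ is closed and has half of the total length. Two such sets must meet, since the circle is connected. After a rotation of $\xi$ we can therefore assume that
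\begin{equation}\label{sign}
\re e_j\le0\qquad\text{whenever }\Lambda_j\ne0.
\end{equation}

\smallskip
{\em The nonlinear system.} Use the maximum norm on $\C^3$, and let $L>2\|C\|$ be a large integer. The substitution $z=\hat\gamma+\xi^L\hat Pv$ turns \eqref{ode} into $\xi v'=(\Lambda+C-L)v+\cdots$. The dots are at least quadratic in $v$, and their order in $\xi$ is at least $L$ minus a constant, hence positive. Replacing $\hat\gamma$ and $\hat P$ by truncations $\gamma$ and $P$ of high order changes the equation only by terms divisible by $\xi$. Thus $z=\gamma+\xi^LPv$ transforms \eqref{ode} into
\begin{equation}\label{fix}
\Big(\xi\frac d{d\xi}+L-\Lambda\Big)v=Cv+\xi H(\xi,v),
\end{equation}
with $H$ holomorphic near $(0,0)$. We may also assume $\ord(\xi^LP)>\ord\gamma$.

Put $d=\kappa-\frac12$, and choose $\varepsilon>0$ with $\kappa(\pi-3\varepsilon)>d\pi$. Set $\xi=\tau^{-1/d}$, using the principal branch on
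\[
\Sigma=\{\tau\in\C:\ |\arg(\tau-R)|<\pi-\varepsilon\}.
\]
Notice that $|\tau|\ge R\sin\varepsilon$ on $\Sigma$. We claim that, for large $R$, each operator $\xi\,d/d\xi+L-\Lambda_j$ has a right inverse $K_j$ of norm at most $1/L$ on the space of bounded holomorphic functions on $\Sigma$.

If $\Lambda_j=0$, take $K_jf(\xi)=\int_0^1s^{L-1}f(s\xi)\,ds$. This is well defined because $\Sigma$ is stable under dilations of ratio at least $1$.

If $\Lambda_j\ne0$, use the variable $\zeta=\xi^{-d_j}=\tau^\theta$, where $\theta=d_j/d\in(0,1)$. The operator becomes $-d_j\zeta(d/d\zeta-\psi)$, where $\psi=(L-\Lambda_j)/(d_j\zeta)$ tends to $-e_j/d_j$ at infinity. The image $\Sigma^\theta$ of $\Sigma$ is bounded by the two arcs $s\mapsto(R+se^{\pm i(\pi-\varepsilon)})^\theta$, $s\ge0$. Their tangents have arguments in $\pm[\theta(\pi-\varepsilon),\pi-\varepsilon]$. So $\Sigma^\theta$ is the region to the right of a Lipschitz graph over the imaginary axis, with Lipschitz constant independent of $R$. By \eqref{sign} we can then choose a unit complex number $\omega_j$, close to $1$ and independent of $R$, such that
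\[
\re(e_j\omega_j)<0\qquad\text{and}\qquad\Sigma^\theta+\R^+\omega_j\subset\Sigma^\theta .
\]
For large $R$ we have $\re(\psi\omega_j)\ge\delta$ on $\Sigma^\theta$, with $\delta>0$ independent of $R$. Hence
\[
K_jf(\zeta)=\int_\zeta^{\zeta+\omega_j\infty}\exp\Big(-\int_\zeta^s\psi\Big)\frac{f(s)}{d_js}\,ds
\]
is a right inverse of norm at most $\delta^{-1}(R\sin\varepsilon)^{-\theta}$. The claim follows.

Let $K$ be the diagonal operator with entries $K_j$. Fix a small closed ball about $0$ in the space of bounded holomorphic maps $\Sigma\to\C^3$, of radius independent of $R$. For large $R$ the map $v\mapsto K(Cv+\xi H(\xi,v))$ is a contraction of this ball, and its fixed point solves \eqref{fix}. We obtain a solution $z\not\equiv O$ of \eqref{ode} on $\Sigma$ which tends to $O$ at infinity.

\smallskip
{\em Conclusion.} By \eqref{time}, $\log t=\frac\kappa d\log\tau+\log\omega+o(1)$ as $\tau\to\infty$ with $|\arg\tau|<\pi-2\varepsilon$. By Rouch\'e's theorem this relation can be inverted for large $|t|$ in the sector $|\arg t-\arg\omega|<\frac\kappa d(\pi-3\varepsilon)$ of the Riemann surface of the logarithm. So $z$ becomes a solution $u(t)$ of $u'=X(u)$ on a sector of opening greater than $2\pi$. Lemma \ref{univ}, applied to circles, shows that $u(e^{2\pi i}t)=u(t)$ whenever both sides are defined. Thus $u$ is single-valued on a punctured neighbourhood of infinity.
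\end{proof}

We now look for a formal separatrix at the radial points, beginning with the easier ones.

\begin{prop}\label{easy}
Assume that near a point $p\in D$ of some model $X=x^aY$, where $Y$ is logarithmic and $Y[p]\in\C^*\cC_p$. Then $X$ has a separatrix.
\end{prop}

\begin{proof}
We may assume $Y[p]=\sum\lambda_j(x_j\partial_{x_j})[p]\in\cC_p$. By Lemma \ref{pos}, $\kappa:=\langle a,\lambda\rangle>0$. Since $p$ is a zero of $Y$, the flow $\phi^s(q)$ of $Y$ is defined near $\{p\}\times\C$. For $q\notin D$, the time of $X$ that elapses along $\phi^s(q)$, as $s$ goes from $0$ to $\tau$, is $x^{-a}(q)\Theta(q,\tau)$, where
\[
\Theta(q,\tau)=\int_0^\tau\exp\Big(-\int_0^s\langle a,A\rangle(\phi^{s'}(q))\,ds'\Big)ds .
\]
The function $\Theta$ is holomorphic also for $q\in D$, and $\Theta(p,\tau)=(1-e^{-\kappa\tau})/\kappa$ has a simple zero at $2\pi i/\kappa$. So there is a holomorphic germ $\tau(q)$ with $\tau(p)=2\pi i/\kappa$ and $\Theta(q,\tau(q))\equiv0$.

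By Lemma \ref{univ}, the germ $F(q)=\phi^{\tau(q)}(q)$ satisfies $\pi\circ F=\pi$. By the identity principle $F\in G$, so $F^N$ is the identity for $N=|G|$. This means that $\phi^{T(q)}(q)=q$, where $T=\sum_{k=0}^{N-1}\tau\circ F^k$. The periods of a nonconstant solution form a discrete set, so $T$ is a first integral of $Y$. Therefore the flow of $W=TY/(2\pi i)$ is $2\pi i$-periodic.

The imaginary times of this flow give an action of the circle which fixes $p$ and preserves each branch of $D$. Averaging over the circle yields coordinates $(\tilde x,\tilde y)$ in which $W$ is linear and diagonal with integer eigenvalues, and $\tilde x_j$ is $x_j$ times a unit. The eigenvalue of $\tilde x_j$ is $n_j=N\lambda_j/\kappa\ge0$. For small $\delta\ne0$ the curve
\[
\tilde x=(\delta\xi^{n_1},\dots,\delta\xi^{n_r}),\qquad\tilde y=0,\qquad|\xi|<1,
\]
is tangent to $W$ and meets $D$ exactly at $\xi=0$. Its projection is a separatrix.
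\end{proof}

The remaining case leads to a corner like the one studied in \cite{Mo}, with an additional fast variable $w$.

\begin{prop}\label{corner}
Assume that $X$ has no formal separatrix. After multiplying $X$ by a constant, there are a model and a point $p\in D$ with $r=2$ near which $X=x^aY$, with $Y$ logarithmic, and the following properties hold for some monomial $g=x_1^{b_1}x_2^{b_2}\ne1$, some $\beta\in\C^*$ and some $\hat\ell_1,\hat\ell_2\in\C[[x_1,x_2]]$.
\begin{enumerate}
\item[(i)] For every $N\ge2$ there is an adapted chart $(x_1,x_2,w)$ in which
\begin{equation}\label{nf}
Y=\sum_{j=1}^2\big(g\,\ell_j(x)+wM_j\big)\,x_j\partial_{x_j}+\big(wU+g^NV\big)\,\partial_w ,
\end{equation}
with $\ell_j$, $M_j$, $U$, $V$ holomorphic, $U(p)=\beta$ and $\ell_j\equiv\hat\ell_j\bmod g^{N-1}$.
\item[(ii)] The numbers $\lambda_j=\hat\ell_j(0)$ satisfy $\lambda_1=1$, and $\lambda_2$ is zero or a positive irrational number.
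\item[(iii)] $a_1>0$ and $a_2>0$.
\item[(iv)] $\hat\ell_2(0,x_2)\not\equiv0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M_0$ be given by Lemma \ref{model}, and let $\{p_k\}$ be given by Corollary \ref{chain}. Suppose that $p_k$ is elementary, and write $X=x^aY$ there. If $Y[p_k]\ne0$, then $Y[p_k]\in\C^*\cC_{p_k}$ because $p_k$ is radial, and Proposition \ref{easy} gives a separatrix. So $Y[p_k]=0$, and $p_{k+1}$ is elementary by Lemma \ref{model}. By induction, for every $k$ we have $Y[p_k]=0$, and $DY_{p_k}$ is not nilpotent.

\smallskip
{\em The center surface.} Since $A_j(p_k)=0$, the forms $dx_j$ vanish on the image of $DY_{p_k}$. Hence they are independent on its generalized kernel, which therefore has dimension one or two. By the formal Poincar\'e--Dulac theorem (\cite{IY}), there is a smooth formal invariant manifold $\hat S_0$ through $p_0$ tangent to the generalized kernel. It is not contained in $D$. Since there is no formal separatrix, it is not a curve. So the eigenvalues at $p_0$ are $0$, $0$ and some $\beta\ne0$.

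The point $p_1$ is an eigendirection of $DY_{p_0}$. Its eigenvalue is the value at $p_1$ of the coefficient $A_j$ of the lift of $Y$ associated with the new exceptional divisor, so it is zero. Hence $p_1$ lies on the proper transform $\hat S_1$ of $\hat S_0$. By \eqref{eig}, $\hat S_1$ is again tangent to the generalized kernel. Continuing, we get smooth formal invariant surfaces $\hat S_k$ through $p_k$, each obtained from the previous one by blowing up a point. On each of them $x_1,\dots,x_r$ are part of a coordinate system; in particular $r\le2$.

Let $I$ be the ideal generated by the coefficients of $Y$ at $p_k$. It contains a power of $x_1\cdots x_r$, because $Y$ has no zeros outside $D$. Hence
\[
Y|_{\hat S_k}=gZ,
\]
where $g=x^b$ is a monomial and $Z$ is a formal logarithmic vector field on $\hat S_k$ with coprime coefficients $\hat\ell_1,\hat\ell_2$.

By Seidenberg's theorem \cite{S}, for large $k$ the formal foliation defined by $Z$ is regular or reduced at $p_k$. Reduced means that the eigenvalues are not both zero and that their ratio is not a positive rational number. In that case there are exactly two formal invariant curves, and they are smooth and transverse. Fix such a $k$, and write $p=p_k$ and $\hat S=\hat S_k$. All formal invariant curves through $p$ lie in $D$, so there are two possibilities.
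\begin{enumerate}
\item[(a)] $r=1$. The foliation is regular, with leaf $\{x_1=0\}$. In coordinates $(x_1,y)$ on $\hat S$, the coefficient of $\partial_y$ in $Z$ is a unit.
\item[(b)] $r=2$. Either the foliation is reduced and both axes are invariant, or it is regular and one axis is a leaf. In the second case exactly one $\hat\ell_j$ is a unit. In both cases $(\hat\ell_1(0),\hat\ell_2(0))\ne0$, and the ratio of these numbers is not a positive rational number.
\end{enumerate}
In particular $Z[p]\ne0$. Since $Y[p]=0$, we have $g\ne1$.

\smallskip
{\em Proof of (i) and (ii).} Let $\hat w$ be a reduced equation of $\hat S$, so that $Y(\hat w)=\hat U\hat w$. Denote again by $\beta$ the nonzero number $\hat U(p)$. The completion of $I$ is $(\hat w,g)$. Now $Y$ sends every formal series into this ideal, and $Y(g)\in gI$. Hence $Y$ sends $(\hat w,g^N)$ into $(\hat w,g^{N+1})$.

Choose a holomorphic $w_0$ with the same $1$-jet as $\hat w$, and put $w_N=Y^N(w_0)$. Then $w_N\in(\hat w,g^N)$, and its linear part is that of $\beta^N\hat w$. Therefore $(w_N,g^N)=(\hat w,g^N)$. Take $w=w_N$ as third coordinate, the first two being $(x_1,x_2)$ or, in case (a), $x_1$ and a holomorphic $y$. Modulo $(w,g^N)$ the coefficients of $Y$ are $g\hat\ell_1$, $g\hat\ell_2$ and $0$. Expanding them in $w$ gives \eqref{nf}, with $\partial_y$ in place of $x_2\partial_{x_2}$ in case (a).

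Since $p$ is radial, there are $q_k\to p$ and $c_k\in\C^*$ with $c_kY[q_k]\to v\in\cC_p$. By \eqref{kill},
\[
c_kw(q_k)=dw_{N-1}(c_kY[q_k])\to0 .
\]
So \eqref{nf} shows that $v$ is proportional to the vector with coefficients $(\hat\ell_1(0),\hat\ell_2(0),0)$. This excludes (a). In case (b) it gives (ii), after multiplying $X$ by a constant and possibly exchanging $x_1$ and $x_2$.

\smallskip
{\em Proof of (iii).} We have $X|_{\hat S}=x^{a+b}Z$, and $a_j+b_j>0$ by Lemma \ref{pos}. So, on the fraction field of $\C[[x_1,x_2]]$, the derivation $X|_{\hat S}$ strictly increases the order of vanishing along $\{x_j=0\}$.

The Jacobian of $\pi$ is a monomial times a unit. Thus $d\hat w=\sum\eta_l\,dz_l$, where the $z_l$ are the coordinates of $\C^3$ and the $\eta_l$ are formal series divided by monomials in $x$. The row vector $\eta$ does not vanish identically on $\hat S$. The Lie derivative of $d\hat w$ along $X$ is $d(x^a\hat U\hat w)$. Restricting coefficients to $\hat S$, we get
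\[
X(\eta)+\eta\,DX(\pi)=x^a\hat U\eta .
\]
Lemma \ref{val}, applied to the transposed equation, gives $a_j>0$.

\smallskip
{\em Proof of (iv).} Suppose $\hat\ell_2(0,x_2)\equiv0$. Take $N=3$, and let $p'=(0,\delta,0)$ with $\delta\ne0$ small.

Assume first $b_1=0$. The vector field $Y$ vanishes, in the ordinary sense, along the formal curve $\{x_1=\hat w=0\}$. So does $w=Y(w_2)$, and hence this curve is $\{x_1=w=0\}$. The only branch of $D$ through $p'$ is $\{x_1=0\}$, and
\[
Y[p']=\delta^{b_2}\ell_1(0,\delta)\,(x_1\partial_{x_1})[p']\ne0 .
\]
Proposition \ref{easy} gives a separatrix, a contradiction.

Assume now $b_1>0$. Then $x_1$ divides both $g$ and $\ell_2$. Put $w=g^2v$, so that $Y(v)=v(U-2\langle b,A\rangle)+gV$. The equations of the trajectories, with $x_1$ as independent variable, take the form
\[
\frac{dx_2}{dx_1}=\Phi_1,\qquad v=x_1^2\,\Phi_2\,\frac{dv}{dx_1}+x_1\Phi_3,
\]
where the $\Phi_l$ are holomorphic in $(x_1,x_2,v)$ near $(0,\delta,0)$. Starting from $x_2(0)=\delta$ and $v(0)=0$, they determine the Taylor coefficients of each degree from those of lower degree. We obtain a formal invariant curve through $p'$ which is not contained in $D$, again a contradiction.
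\end{proof}

If $\lambda_2=0$ and $\hat\ell_2(0,x_2)$ has order $n$, the trajectories of the slow part of \eqref{nf} are modelled on the logarithmic curves $x_2^n\sim c/\log x_1$. The next proof follows such a curve for one full turn of the time variable, along a path on which $w$ is contracted.

\begin{prop}\label{multi}
A semicomplete vector field $X$ cannot satisfy (i)--(iv) of Proposition \ref{corner}.
\end{prop}

\begin{proof}
If $\lambda_2=0$, write $\hat\ell_2(0,x_2)=\alpha x_2^n+\cdots$ with $\alpha\ne0$ and $n\ge1$. Otherwise put $n=1$. Take $N=n+3$ in \eqref{nf}, set $w=g^{N-1}v$, and let $\sigma$ be the time of $Y/g$. For $|v|\le1$ and $x\to0$ the equations of motion are
\begin{equation}\label{slow}
\frac{d\log x_j}{d\sigma}=\ell_j(x)+O(g^{n+1}),\qquad
g\frac{dv}{d\sigma}=(\beta+o(1))v+O(g),\qquad
\frac{dt}{d\sigma}=x^{-a-b}.
\end{equation}
Put $\rho=\langle b,\lambda\rangle$, $\kappa=\langle a+b,\lambda\rangle$ and $\theta=\rho/\kappa$. By (ii) and (iii), $0\le\theta<1$.

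\smallskip
{\em The path.} There is a piecewise smooth path $\sigma_0\colon[0,1]\to\C$ from $0$ to $2\pi i/\kappa$ such that, for some $\delta>0$,
\begin{equation}\label{path}
\re\big(ie^{i\pi\theta}e^{-\rho\sigma_0(s)}\sigma_0'(s)\big)<-\delta\qquad\text{for all }s .
\end{equation}
If $\rho=0$, take the segment. If $\rho>0$, let $\tau(s)$ run at constant speed along the broken line from $e^{i\pi\theta}$ to $1$ to $e^{-i\pi\theta}$. This line avoids $(-\infty,0]$, so we can put $\sigma_0=(i\pi\theta-\log\tau)/\rho$ with the principal logarithm. The left side of \eqref{path} is then $\operatorname{Im}\tau'(s)/\rho$, a negative constant.

The paths $\sigma_\zeta(s)=\sigma_0(s)+s\zeta$ also satisfy \eqref{path} for $\zeta$ in a small closed disc centered at $0$.

\smallskip
{\em The solution along the path.} For small $\varepsilon>0$ choose $x^0$ such that
\[
|x_1^0|=\varepsilon^{n+1},\qquad|x_2^0|=\varepsilon,\qquad\beta/g(x^0)\in\R^+\,ie^{i\pi\theta}.
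\]
This is possible because $g\ne1$. Solve \eqref{slow} along $\sigma_\zeta$, starting from $x=x^0$ and $v=0$. All estimates below hold as $\varepsilon\to0$, uniformly in $s$ and $\zeta$.

As long as $|v|\le1$, the first equation shows that $|x_j|$ is comparable to $|x_j^0|$, and then that
\begin{equation}\label{est}
x_j=x_j^0\,e^{\lambda_j\sigma+o(1)},\qquad g=g(x^0)\,e^{\rho\sigma+o(1)} .
\end{equation}
At a first point where $|v|=1$ we would have, by \eqref{path},
\[
\frac d{ds}\log|v|=\Big|\frac{\beta}{g(x^0)}\Big|\Big(\re\big(ie^{i\pi\theta}e^{-\rho\sigma_\zeta}\sigma_\zeta'\big)+o(1)\Big)<0 ,
\]
which is impossible. So the solution exists along the whole path, with $|v|<1$, and \eqref{est} holds throughout.

\smallskip
{\em Closing up the time.} By \eqref{slow} and \eqref{est}, the total variation $t(1)-t(0)$ is a holomorphic function of $\zeta$ of the form
\[
(x^0)^{-a-b}\Big(\frac{1-e^{-\kappa\zeta}}\kappa+o(1)\Big).
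\]
By Hurwitz's theorem it vanishes for some $\zeta=o(1)$. For this $\zeta$, Lemma \ref{univ} says that the two ends of our trajectory have the same image under $\pi$. So an element of $G$ sends one end to the other. This element cannot exchange the two branches of $D$, since $x_1=o(x_2)$ at both ends and the moduli change by bounded factors. Hence the integrals $\Delta_j=\int d\log x_j$ along the trajectory belong to the discrete set $\frac{2\pi i}{|G|}\Z$.

On the other hand $\Delta_j\to2\pi i\lambda_j/\kappa$. Thus $\Delta_j=2\pi i\lambda_j/\kappa$ for small $\varepsilon$, and $\lambda_2=\Delta_2/\Delta_1$ is rational. By (ii) we get $\lambda_2=0$, and so $\Delta_2=0$. But now $x_1=O(\varepsilon^{n+1})$, $g=O(\varepsilon)$ and $x_2=x_2^0(1+o(1))$ along the trajectory. By (i) and \eqref{slow},
\[
\Delta_2=\int\big(\alpha x_2^n+O(\varepsilon^{n+1})\big)\,d\sigma=\alpha\,(x_2^0)^n\Big(\frac{2\pi i}\kappa+o(1)\Big)\ne0 .
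\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $DX_O$ is nilpotent, Propositions \ref{corner} and \ref{multi} show that $X$ has a formal separatrix. Proposition \ref{formal} then gives the solution $u$, and $\xi\mapsto u(1/\xi)$ extends to a separatrix.

If $DX_O$ is not nilpotent, the existence of a separatrix is classical. Let $\alpha$ be an eigenvalue of maximal modulus, with eigenvector $v$. Since $k\alpha-DX_O$ is invertible for all $k\ge2$, the system $\alpha\xi z'=X(z)$ has a formal solution $z=\xi v+\cdots$. It converges because the system is of Briot--Bouquet type.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ghys}]
Write $u(t)=vt^{-k}+O(t^{-k-1})$, with $v\ne0$ and $k\ge1$. The equation $u'=X(u)$ reads
\[
-kv\,t^{-k-1}+O(t^{-k-2})=X_2(v)\,t^{-2k}+O(t^{-2k-1}).
\]
This forces $k=1$ and $X_2(v)=-v$. In particular $X_2\ne0$, and the separatrix $u(1/\xi)=\xi v+\cdots$ is smooth.
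\end{proof}

\begin{proof}[Proof of Corollary \ref{stein}]
By completeness, $u$ extends to a solution defined on all of $\C$. It has a limit at infinity, so it defines a nonconstant holomorphic map $\Pal^1\to V$. A Stein manifold admits no such map.
\end{proof}

\begin{remark}\label{higher}
Section 3 and Proposition \ref{easy} do not depend on the dimension. Besides Theorem \ref{MP}, dimension three is used twice. In Proposition \ref{corner} it makes the center manifold a curve or a surface. In Proposition \ref{formal} it leaves at most two nonzero exponents $\Lambda_j$; with three of them, condition \eqref{sign} cannot always be achieved. For this reason our argument does not decide Ghys' conjecture for $n\ge4$.
\end{remark}

\end{document}
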